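\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remarks}[Theorem]{Remarks}

\begin{document}
\title{A kinetic limit for the Maxwell-Bloch system of a dense vapour}
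\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We derive the nonlinear optics of a dense vapour from the master equation of $N$ atoms in free flight, coupled by the resonant dipole interaction with strength $1/N$ and without any cut-off. Molecular chaos propagates on every bounded time interval, at an algebraic rate and for large data. Because of the $|x|^{-3}$ singularity, the limit is not the mean field equation. Besides the Lorentz local field, it contains a Boltzmann operator without cut-off in the impact parameter. For two-level atoms the limit equation is explicit.
\end{abstract}

\section{Introduction}
This paper concerns the microscopic origin of the equations of resonant optics in a gas. Atoms with $n$ internal levels are described by a positive semidefinite $n\times n$ matrix $F_t(x,v)$, whose trace is their density in phase space. The Maxwell-Bloch system with local field correction and collisional self-broadening reads
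\begin{equation}\label{MB}
\partial_tF+v\cdot\nabla_xF=-\ii\bigl[h_0+h[F],F\bigr]+Q(F,F),
\end{equation}
where $h_0$ contains the incident light and
\begin{equation}\label{local}
h[F]=-\bigl(d^*\cdot\mathbf E_{\rm loc}+\text{h.c.}\bigr),\qquad
\mathbf E_{\rm loc}=\mathbf E+\frac{4\pi}3\mathbf P,\qquad
\mathbf P=\int\tr(dF)\,\dd v.
\end{equation}
Here $d=(d_1,d_2,d_3)$ is the lowering part of the dipole operator, and $\mathbf E$ is the outgoing solution of $\nabla\times\nabla\times\mathbf E-\mathbf E=4\pi\mathbf P$. The operator $Q$, defined in Section~\ref{sec:kinetic}, accounts for binary encounters that change the internal states. We set $\hbar$ and the wave number of the transition equal to $1$.

The terms $h[F]$ and $Q$ come from the same interaction, which behaves like $|x|^{-3}$ at short distances. For $h[F]$ one treats it as a mean field, and for $Q$ as a sequence of independent collisions. There is no evident separation of scales behind this, since every dyadic range of distances contributes the same amount to $\int|x|^{-3}\dd x$.

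\subsection{Previous results}
The correction $\frac{4\pi}3\mathbf P$ goes back to Lorentz \cite{Lorentz}. The collision term belongs to the impact theory of line broadening of Anderson and Baranger \cite{Anderson,Baranger}, in the version where the atoms follow classical paths \cite{SVC}. For resonant gases, the two effects are discussed together by Friedberg, Hartmann and Manassah, 1973 \cite{FHM} and by Leegwater and Mukamel, 1994 \cite{LM}. Both are measured in thin cells of hot vapour \cite{Keaveney}. See \cite{Alaeian} for simulations with moving atoms and \cite{SPC} for a recent diagrammatic theory of dilute clouds. The derivations in this literature are formal. Javanainen, Ruostekoski, Li and Yoo \cite{JRLY1,JRLY2} stress that the factorization of correlations behind standard optics is uncontrolled. Their simulations of atoms at rest show that it can fail, and they conclude that the microscopic basis of the local field correction is not fully understood.

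Rigorous mean field limits for open quantum spin systems go back to Hepp and Lieb, 1973 \cite{HL} and Alicki and Messer, 1983 \cite{AM}. A quantitative version is due to Amini and Chalal, 2026 \cite{AC}. These results concern bounded interactions. For a kernel of degree $-3$, H\"ofer, Mecherbet and Schubert \cite{HMS} show, in the setting of suspensions, that a mean field description need not exist.

On the collisional side, D\"umcke, 1985 \cite{Duemcke} derives a linear equation for one finite-level system in a free gas. Carlen, Carvalho and Loss, 2019 \cite{CCL} obtain a nonlinear quantum Boltzmann equation from a model in which random binary collisions are postulated. For Newtonian particles, the Boltzmann equation has been derived for interactions of finite range \cite{Lanford,DHM,DJW,OpenAI}, and Ayi \cite{Ayi} obtains a linear equation without cut-off for very rapidly decaying potentials.

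We prove that \eqref{MB} is the exact large $N$ limit of the many-atom master equation with classical straight paths and the true dipole singularity. To our knowledge, no such derivation was known, even for short times. The trajectories are prescribed in this model, so the result says nothing about Newtonian particles with long-range forces.

The main step shows that all distances between the collisional and the macroscopic scale are negligible, whatever the quantum state may be. For this we combine velocity averaging \cite{GLPS} with a sampling estimate for the cut norm, of the kind found in \cite{AFKK,RV}. We also use Lieb-Robinson bounds in terms of self-avoiding paths, due to Chen and Lucas \cite{CL} (see \cite{RWW} for dissipative dynamics), and the Lipschitz seminorms of \cite{DMTL}. As in the work of Lazarovici and Pickl \cite{LP} on the Vlasov-Poisson system, the logarithmic divergence of a truncated $|x|^{-3}$ integral is set against an algebraic gain from a law of large numbers along independent trajectories. To reach arbitrary times we let an exponent decay in time, in the manner of Yudovich \cite{Yudovich}. We prove the versions of these tools that we need.

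\section{The microscopic model}
For $z=(x,v)\in\IR^6$ we write $x(t)=x+tv$ and $z(t)=(x(t),v)$. Let $F_0\ge0$ be a Borel matrix function such that $f_0:=\tr F_0$ is a probability density with
\begin{equation}\label{decay}
f_0(z)\le C_f\,e^{-|z|/C_f}.
\end{equation}
We write $F_0=f_0\varrho_0$, where $\varrho_0(z)$ is a density matrix for every $z$. The points $z_1,\dots,z_N$ are independent with law $f_0$, and $x_{ij}(t):=x_i(t)-x_j(t)$. The internal state is a density matrix $\Gamma_t$ on $(\IC^n)^{\otimes N}$, with $\Gamma_0=\bigotimes_i\varrho_0(z_i)$. It evolves by $\frac{\dd}{\dd t}\tr(\Gamma_tA)=\tr(\Gamma_t\,\cL(t)A)$, where
\begin{align}
\cL(t)A&=\ii[H(t),A]+\frac1{2N}\sum_{i,j=1}^N\sum_{a,b=1}^3\Upsilon_{ab}(x_{ij}(t))\Bigl(d^*_{a,i}[A,d_{b,j}]+[d^*_{a,i},A]d_{b,j}\Bigr),\label{generator}\\
H(t)&=\sum_ih_0(t,x_i(t))_i+\frac1N\sum_{i<j}(W+U)(x_{ij}(t))_{ij}.\label{hamiltonian}
\end{align}
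The subscripts $i,j$ indicate the tensor factors, or sites, on which an operator acts. We write $\|\cdot\|$ for the operator norm.

\begin{Definition}\label{Def:interaction}
The interaction is \emph{of dipole type} if the following holds.
\begin{enumerate}[i)]
\item $W$ and $U$ are continuous maps from $\IR^3\setminus\{0\}$ to the Hermitian operators on $\IC^n\otimes\IC^n$. They are invariant under $x\mapsto-x$ combined with the exchange of the two factors.
\item $W$ is homogeneous of degree $-3$ with $\int_{S^2}W=0$, and $\|U(x)\|\le C(1+|x|^{-1})$.
\item $\Upsilon$ is continuous, and the matrix $(\Upsilon_{ab}(y_i-y_j))_{(i,a),(j,b)}$ is positive semidefinite for every finite family of points $y_i$.
\item $h_0(t,x)$ is Hermitian, bounded and Borel.
\end{enumerate}
\end{Definition}

\noindent Almost surely no $x_{ij}(t)$ vanishes, so the dynamics is well defined. The main example is Lehmberg's master equation \cite{Lehmberg}, for which
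\begin{equation}\label{optical}
\begin{gathered}
W+U=-\sum_{a,b}\operatorname{Re}\mathsf G_{ab}\,(d_a^*\otimes d_b+d_a\otimes d_b^*),\qquad
\Upsilon=2\operatorname{Im}\mathsf G,\\
\mathsf G(x)=(1+\nabla\otimes\nabla)\frac{e^{\ii|x|}}{|x|}\quad(x\ne0).
\end{gathered}
\end{equation}
It is of dipole type because $\operatorname{Re}\mathsf G=\nabla\otimes\nabla|x|^{-1}+O(1+|x|^{-1})$ and $\operatorname{Im}\mathsf G=\frac1{4\pi}\int_{S^2}(1-\nu\otimes\nu)e^{\ii\nu\cdot x}\dd\nu$. The scaling describes a sample with many atoms per cubic wavelength, in which the Lorentz shift is comparable to the Doppler width. Spins with magnetic dipole coupling are a second example, with $U=0$ and $\Upsilon=0$.

\subsection{The kinetic equation and its regularization}\label{sec:kinetic}
For $R>0$ let
\begin{align*}
V^R(x)&=(W+U)(x)\one_{|x|>1/R}+\Bigl(\frac1{2\ii}\sum_{a,b}\Upsilon_{ab}(x)\,d_a^*\otimes d_b+\text{h.c.}\Bigr),\\
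h^R[F](x)&=\iint\tr_2\bigl(V^R(x-y)\,(1\otimes F(y,v))\bigr)\,\dd y\,\dd v.
\end{align*}
For a relative velocity $w\neq0$ and an impact parameter $b\in w^\perp\setminus\{0\}$, let $S^R(b,w)$ be the unitary propagator, from $s=-\infty$ to $s=+\infty$, of the Hamiltonian $W(b+sw)\one_{|b+sw|\le R}$. We set
\begin{align*}
\cK^R_wA&=|w|\int_{b\perp w,\ |b|\le R}\bigl(S^R(b,w)\,A\,S^R(b,w)^*-A\bigr)\,\dd b,\\
Q^R(F,F')(x,v)&=\int\tr_2\cK^R_{v-v'}\bigl(F(x,v)\otimes F'(x,v')\bigr)\,\dd v'.
\end{align*}
The operators $h=h^\infty$ and $Q=Q^\infty$ in \eqref{MB} are the limits as $R\to\infty$. Their existence is shown in Section~\ref{sec:existence}. The \emph{regularized equation} is \eqref{MB} with $h^R$ and $Q^R$.

In the case \eqref{optical} we have $V^R=-(\sum\mathsf G_{ab}\,d_a^*\otimes d_b+\text{h.c.})$ for $|x|>1/R$. Hence $h[F]$ has the form \eqref{local} with $\mathbf E_{\rm loc}=\text{p.v.}\,\mathsf G*\mathbf P$. In the sense of distributions, $(1+\nabla\otimes\nabla)(e^{\ii|x|}/|x|)=\text{p.v.}\,\mathsf G-\frac{4\pi}3\delta$, and the convolution of this distribution with $\mathbf P$ is $\mathbf E$. Thus $\mathbf E_{\rm loc}=\mathbf E+\frac{4\pi}3\mathbf P$.

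\subsection{The Heisenberg picture}
For $s\le t$ define $\cU_{s,t}$ by $\partial_s\cU_{s,t}=-\cL(s)\cU_{s,t}$ and $\cU_{t,t}=\mathrm{id}$. Then $\tr(\Gamma_tA)=\tr(\Gamma_s\,\cU_{s,t}A)$. By iii), $\cL$ is of Lindblad form \cite{Lindblad}, so $\cU_{s,t}$ is unital and completely positive. In particular it is a contraction for $\|\cdot\|$. This remains true if all terms of $\cL$ that involve a given set of atoms are deleted.

A \emph{term on} $X\subset[N]:=\{1,\dots,N\}$ is a linear map on observables that acts only on the sites in $X$ and annihilates the identity. We can write $\cL=\sum_i\cL_i+\sum_{i<j}\cL_{ij}$ with terms on $\{i\}$ and $\{i,j\}$. Terms on disjoint sets commute, and the commutator of terms on $X$ and $Y$ is a term on $X\cup Y$.

Let $\ell_i(A)$ be the distance from $A$ to the operators that act trivially on site $i$. The normalized partial trace $\mathcal P_i$ satisfies $\|A-\mathcal P_iA\|\le2\ell_i(A)$. A term $\cL_X$ on $X$ annihilates $\prod_{i\in X}\mathcal P_iA$, so
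\begin{equation}\label{term}
\|\cL_XA\|\le2\|\cL_X\|\sum_{i\in X}\ell_i(A).
\end{equation}

\section{Existence of solutions}\label{sec:existence}
We begin with the two principal values. Let $W_{r,r'}:=W\one_{r<|x|\le r'}$.

\begin{Lemma}\label{Lemma:pv}
\begin{enumerate}[a)]
\item The Fourier transform satisfies $\|\widehat W_{r,r'}(\xi)\|\le C\min\{1,r'|\xi|\}$.
\item The limit $\cK_w=\lim_{R\to\infty}\cK^R_w$ exists and depends only on $w/|w|$. Moreover $\|\cK^R_w\|\le C$ and $\|\cK^R_w-\cK_w\|\le CR^{-1}|w|^{-1/2}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
a) Since $W$ has mean zero on spheres, we may subtract any radial function from $e^{-\ii\xi\cdot x}$. Subtracting $1$ gives the bound $Cr'|\xi|$. If we subtract $\cos(|\xi||x|)$, the radial integral in the direction $\nu$ is $O(1+|\log(|\nu\cdot\xi|/|\xi|)|)$, which is integrable on $S^2$.

b) By homogeneity, $\cK^R_w=\cK^r_{w/|w|}$ with $r=R|w|^{1/2}$. So let $|w|=1$. Clearly $\|\cK^r_w\|\le2\pi r^2$ and $\|S^r-1\|\le C\min\{1,|b|^{-2}\}$. For $2\le r\le r'\le2r$ we have $S^{r'}=S_+S^rS_-$, where $S_\pm=1+O(r^{-2})$ are the propagators of $W_{r,r'}$ along the half-lines $\pm s>0$. For $\|A\|\le1$ it follows that
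\[
S^{r'}A(S^{r'})^*-S^rA(S^r)^*=-\ii\Bigl[\int W_{r,r'}(b+sw)\,\dd s,\,A\Bigr]+O\bigl(r^{-4}+r^{-2}\min\{1,|b|^{-2}\}\bigr).
\]
We integrate over $|b|\le r'$. The commutator drops out because $\int W_{r,r'}=0$. Thus $\|\cK^{r'}_w-\cK^r_w\|\le Cr^{-2}\log r$, and a dyadic sum gives the claim.
\end{proof}

Let $F_t^\sharp(z)=F_t(z(t))$ and $\|F\|_X=\|(1+|z|)^4F\|_{L^2}$, with the Hilbert-Schmidt norm on matrices. This norm controls the norms of $L^1$ and $L^2_xL^1_v$. On a bounded time interval, $\|F_t\|_X$ and $\|F_t^\sharp\|_X$ are comparable. We use the following form of the averaging lemma of \cite{GLPS}, where $\widehat F$ is the Fourier transform in $x$.

\begin{Lemma}\label{Lemma:averaging}
Suppose that $\|F_0\|_X+\sup_{t\le T}\|\partial_tF^\sharp_t\|_X\le1$ and $|\chi(\xi,v)|^2\le r|\xi|$. Then
\[
\int_0^T\!\!\int\Bigl|\int\chi(\xi,v)\widehat F_t(\xi,v)\,\dd v\Bigr|^2\dd\xi\,\dd t\le C_T\,r.
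\]
\end{Lemma}
\begin{proof}
By Duhamel's formula and Minkowski's inequality, it suffices to treat $\widehat F_t=e^{-\ii t\xi\cdot v}\widehat F_0$. Let $\phi(p)$ be the integral of $\chi\widehat F_0$ over the plane $v\cdot\xi=p|\xi|$. By Plancherel's identity in $t$, the time integral is at most $2\pi|\xi|^{-1}\int|\phi|^2\dd p$. By the Cauchy-Schwarz inequality on each plane, this is at most $Cr\int(1+|v|)^8|\widehat F_0|^2\dd v$. Now integrate over $\xi$.
\end{proof}

By a \emph{solution} we mean a measurable $F\ge0$ with $\tr F_t^\sharp=f_0$ that satisfies the equation in integrated form along almost every line $z(t)$. We abbreviate
\[
\cN^R(F,F')=-\ii[h^R[F'],F]+Q^R(F,F').
\]

\begin{Theorem}\label{Thm:existence}
Let $T>0$. Equation \eqref{MB} has a unique solution $F$ on $[0,T]$ with initial datum $F_0$. It satisfies $\|\partial_tF^\sharp\|_X\le C$ and
\begin{equation}\label{consistency}
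\int_0^T\|(\cN^{R'}-\cN^R)(F_t,F_t)\|_X\,\dd t\le CR^{-1/2}\qquad(2\le R\le R'\le\infty).
\end{equation}
Two solutions whose data obey \eqref{decay} satisfy $\|F_t-F'_t\|_X\le C\|F_0-F_0'\|_X$. The constants depend only on $T$, $C_f$ and the interaction.
\end{Theorem}
\begin{proof}
By Lemma~\ref{Lemma:pv}a), the contribution of $W$ to $h^R[F']$ converges in $L^2$ and has norm at most $C\|F'\|_X$. The rest of $h^R[F']$ is bounded in $L^\infty$ by $C\|F'\|_X$. Hence, if $F$ decays exponentially, then uniformly in $2\le R\le\infty$
\begin{equation}\label{bilinear}
\|\cN^R(F,F')\|_X+\|Q^R(F',F)\|_X\le C\|F'\|_X.
\end{equation}
This bounds $\partial_tF^\sharp$ for every solution of \eqref{MB} or of a regularized equation. For all these solutions \eqref{consistency} follows. Indeed, the contribution of $W_{1/R',1/R}$ is $O(R^{-1/2})$ by Lemmas~\ref{Lemma:pv}a) and \ref{Lemma:averaging}, that of $U$ is $O(R^{-2})$, and that of $Q$ is $O(R^{-1})$ by Lemma~\ref{Lemma:pv}b).

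The difference $D=F-F'$ of two solutions with the same $R\le\infty$ obeys
\[
(\partial_t+v\cdot\nabla_x)D=-\ii[h_0+h^R[F],D]+Q^R(D,F)+\cN^R(F',D).
\]
The commutator does not change the Hilbert-Schmidt norm of $D^\sharp(z)$. So \eqref{bilinear} gives $\frac{\dd}{\dd t}\|D^\sharp\|_X\le C\|D^\sharp\|_X$. This proves stability and uniqueness.

Now let $R<\infty$ and freeze the second argument of $\cN^R$. For each $z$, the resulting equation for $F^\sharp_t(z)/f_0(z)$ is a linear Lindblad equation with bounded coefficients, so it preserves density matrices. The map from the frozen argument to the solution is a contraction in the supremum norm of $F^\sharp/f_0$, on time intervals of a fixed length depending on $R$. This gives a solution $F^R$ on $[0,T]$. The estimate for $D$, with \eqref{consistency} as a source, gives $\|F^R_t-F^{R'}_t\|_X\le CR^{-1/2}$ for $R\le R'$. Let $F$ be the limit. By \eqref{consistency} and the bounds on $h$ and $Q$, we have $\cN^R(F^R,F^R)\to\cN^\infty(F,F)$ in $L^1([0,T]\times\IR^6)$. So $F$ is a solution.
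\end{proof}

\section{Statement of the results}
Expectations refer to the points $z_1,\dots,z_N$. The $k$-particle marginal $F^{N,k}_t$ of the microscopic system is defined by
\[
F^{N,k}_t\bigl(z_1(t),\dots,z_k(t)\bigr)=f_0(z_1)\cdots f_0(z_k)\;\IE\bigl[\tr_{k+1,\dots,N}\Gamma_t\,\big|\,z_1,\dots,z_k\bigr].
\]
In $L^1$ norms, matrices carry the trace norm.

\begin{Theorem}[Molecular chaos]\label{Thm:main}
Let the interaction be of dipole type, let $F_0$ satisfy \eqref{decay}, and let $F$ be the solution of \eqref{MB}. There is a constant $c>0$ such that, for every $T>0$ and $k\ge1$,
\begin{equation}\label{main}
\sup_{0\le t\le T}\bigl\|F^{N,k}_t-F_t^{\otimes k}\bigr\|_{L^1(\IR^{6k})}\le C_{k,T}\,N^{-\kappa},\qquad\kappa=c\,e^{-T/c},
\end{equation}
for all $N\ge k$.
\end{Theorem}

\noindent Macroscopic observables thus become deterministic, with respect to both the initial positions and velocities and the quantum measurement.

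\begin{Corollary}
For every Hermitian Borel function $A(z)$ with $\|A\|\le1$ and all $t\le T$,
\[
\IE\,\tr\Bigl[\Gamma_t\Bigl(\frac1N\sum_iA(z_i(t))_i-\int\tr(AF_t)\,\dd z\Bigr)^2\Bigr]\le C_TN^{-\kappa}+\frac4N.
\]
\end{Corollary}
\begin{proof}
Subtract the integral from $A$ and expand the square. The diagonal terms give at most $4/N$, and the others are bounded by \eqref{main} with $k=2$.
\end{proof}

\noindent For two-level atoms the collision integral can be evaluated.

\begin{Theorem}[Two-level atoms]\label{Thm:twolevel}
Consider \eqref{optical} with $n=2$, with $d=e\,\sigma^-$ for a real unit vector $e$, and with $h_0=-(\Omega\sigma^++\overline\Omega\sigma^-)$. Let $f=\tr F$, $p=\tr(\sigma^-F)$, $\mathsf m=\tr(\sigma^zF)$ and
\[
\mathcal Tg(x,v)=2\pi\int\frac{|e\times(v-v')|^2}{|v-v'|^2}\,g(x,v')\,\dd v'.
\]
Then \eqref{MB} consists of free transport for $f$ and of the system
\begin{equation}\label{twolevel}
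\begin{aligned}
(\partial_t+v\cdot\nabla_x)\,p&=-\ii\,\mathsf m\,(\Omega+e\cdot\mathbf E+\mathcal Tp)-p\,\mathcal Tf,\\
(\partial_t+v\cdot\nabla_x)\,\mathsf m&=-4\operatorname{Im}\bigl(\overline p\,(\Omega+e\cdot\mathbf E+\mathcal Tp)\bigr)+f\,\mathcal T\mathsf m-\mathsf m\,\mathcal Tf.
\end{aligned}
\end{equation}
\end{Theorem}
\begin{proof}
Here $W=\psi Y$, with $\psi(x)=|x|^{-3}-3(e\cdot x)^2|x|^{-5}$ and $Y=\sigma_1^+\sigma_2^-+\sigma_1^-\sigma_2^+$. Let $|w|=1$, let $\vartheta$ be the angle between $e$ and $w$, and let $\varphi$ be the angle between $b$ and the projection of $e$ onto $w^\perp$. Then $S^R=e^{-\ii\phi_RY}$ with $\phi_R=\phi-\eta_R$, where
\[
\phi=\int_\IR\psi(b+sw)\,\dd s=-\frac{2\sin^2\vartheta\,\cos2\varphi}{|b|^2},\qquad
\eta_R=\int_{|b+sw|>R}\psi(b+sw)\,\dd s=O(R^{-2}).
\]
The average of $\psi$ over the circle $\{\nu\in S^2:\nu\cdot w=y\}$ is $-2P_2(\cos\vartheta)P_2(y)$, with the Legendre polynomial $P_2$. In polar coordinates we therefore get
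\[
\Delta:=\int_{|b|\le R}\eta_R\,\dd b=2\pi P_2(\cos\vartheta)\int_{-1}^1P_2(y)\log(1-y^2)\,\dd y=2\pi\sin^2\vartheta-\frac{4\pi}3 .
\]
For $\lambda\in\{1,2\}$ and $|b|\le R$ we have $e^{\ii\lambda\phi_R}=e^{\ii\lambda\phi}-\ii\lambda\eta_R+O(R^{-2}\min\{1,|b|^{-2}\})$. The function $\sin\lambda\phi$ has mean zero on circles, and $\int_0^\infty(1-\cos(a/r^2))\,r\,\dd r=\pi|a|/4$. Hence
\[
\lim_{R\to\infty}\int_{|b|\le R}(e^{\ii\lambda\phi_R}-1)\,\dd b=-2\pi\lambda\sin^2\vartheta-\ii\lambda\Delta.
\]
For $S=e^{-\ii\phi Y}$ one has
\begin{align*}
S^*\sigma_1^-S&=\cos\phi\;\sigma_1^-+\ii\sin\phi\;\sigma_1^z\sigma_2^-,\\
S^*\sigma_1^zS&=\sigma_1^z+\tfrac12(1-\cos2\phi)(\sigma_2^z-\sigma_1^z)-\ii\sin2\phi\,(\sigma_1^+\sigma_2^--\sigma_1^-\sigma_2^+).
\end{align*}
Since $\int\Delta\,p(v')\,\dd v'=\mathcal Tp-\frac{4\pi}3e\cdot\mathbf P=:q$, it follows that
\[
\tr(\sigma^-Q)=-p\,\mathcal Tf-\ii\,\mathsf m q,\qquad
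\tr(\sigma^zQ)=f\,\mathcal T\mathsf m-\mathsf m\,\mathcal Tf-4\operatorname{Im}(\overline pq).
\]
The commutator in \eqref{MB} contributes $-\ii\,\mathsf m\,q'$ and $-4\operatorname{Im}(\overline pq')$, with $q'=\Omega+e\cdot\mathbf E+\frac{4\pi}3e\cdot\mathbf P$. Adding the two contributions gives \eqref{twolevel}.
\end{proof}

\begin{Remarks}\mbox{}
\begin{enumerate}[1)]
\item In \eqref{twolevel} the Lorentz factor $4\pi/3$ is replaced by $2\pi\sin^2\vartheta$. This is the depolarization factor of a cylinder along the relative velocity. Its average over all directions is $4\pi/3$. The collisional width $\mathcal Tf$ has the same kernel.
\item The mean field approximation is false in this limit. Without $Q$, equation \eqref{MB} conserves $\int(\mathsf m^2+4|p|^2)/f$. For \eqref{twolevel}, the symmetry of $\mathcal T$ shows that this quantity has derivative at most $-8\int|p|^2\,\mathcal Tf/f$, which is negative unless $p=0$.
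\item Theorem~\ref{Thm:main} requires no smallness and no regularity of the data or of the incident field. Maxwellian velocities and saturated transitions are allowed.
\end{enumerate}
\end{Remarks}

\section{A moving cut-off}
We fix $T$ and $k$ and take $N$ large. Constants $C$ may depend on $T$, $k$, $C_f$ and the interaction. We write $a\lesssim b$ for $a\le C(\log N)^Cb$.

\emph{We may assume that $f_0$ is supported in $|v|\le v_*:=(\log N)^2$.} Indeed, all speeds are at most $v_*$ with probability at least $1-N^{-1}$. Conditioning on this event replaces $F_0$ by its normalized restriction, which satisfies \eqref{decay} with $2C_f$. This changes $F^{N,k}_t$ by $O(N^{-1})$ in $L^1$. By Theorem~\ref{Thm:existence}, the same is true of $F_t$.

Two atoms that pass each other at distance $r$ acquire a phase of order $1/(Nr^2)$. The collisional scale is therefore $\eps:=N^{-1/2}$.

\begin{Definition}
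For an integer $M\geq1$ let
\[
R_0=N^{1/50},\qquad R(t)=R_0^{\,2^{-\lfloor Mt/T\rfloor}},\qquad R_*=R(T).
\]
The \emph{regularized dynamics} $\tilde\cL$, $\tilde\cU$, $\tilde\Gamma$ is obtained by replacing $W+U$ in \eqref{hamiltonian} with
\begin{equation}\label{regularized}
W(x)\one_{|x|\le R(t)\eps}+(W+U)(x)\one_{|x|>1/R(t)}.
\end{equation}
We write $\tilde\varrho^{(k)}_t(z_1,\dots,z_k)=\IE[\tr_{k+1,\dots,N}\tilde\Gamma_t\,|\,z_1,\dots,z_k]$ and $\tilde\varrho_t=\tilde\varrho^{(1)}_t$.
\end{Definition}

Under this dynamics, perturbations grow at a rate of order $\log R(t)$. The precise statements are \eqref{edge} and \eqref{lipschitz} below. They hold for large $N$ with a constant $C_0$ that depends neither on $T$ nor on $M$. We choose $M=\lceil128\,C_0T\rceil$. Since $\int_s^T\log R(u)\,\dd u\le\frac{2T}M\log R(s)$, this gives
\begin{equation}\label{choiceM}
\exp\Bigl(8C_0\int_s^T\log R(u)\,\dd u\Bigr)\le R(s)^{1/8}.
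\end{equation}
An error of size $R(s)^{-1/4}$ made at time $s$ is thus still small at time $T$.

The proof of Theorem~\ref{Thm:main} has three parts. The marginals of the regularized dynamics factorize (Proposition~\ref{Prop:factor}). They are close to those of the true dynamics (Proposition~\ref{Prop:remove}). Finally, $f_0\tilde\varrho_t$ is close to $F^\sharp_t$ (Section~\ref{sec:control}).

\section{A locality bound}
In this section the final time $t\le T$ is fixed.

\begin{Definition}
An \emph{observable with roots} $P\subset[N]$ is a family $(A^J)_{J\subset[N]}$ of operators, measurable in $z_1,\dots,z_N$, with two properties. First, $A^J$ acts trivially on the sites $j\in J$ and does not depend on these $z_j$. Second,
\[
\|A^J-A^{J'}\|\le|P\cap(J'\setminus J)|\qquad\text{for }J\subset J'.
\]
Let $A^J_s$ be the evolution of $A^J$ from time $t$ back to time $s$ under the regularized dynamics with the atoms in $J$ deleted. We omit the superscript $\emptyset$ and set
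\[
\delta_i(s)=\sup_{s\le u\le t}\|A_u-A_u^{\{i\}}\|.
\]
\end{Definition}

\noindent The operator $A^J_s$ still has the first property, so $\ell_i(A_u)\le\delta_i(s)$ for $u\ge s$. A fixed operator $A$ on the sites $P$ with $\|A\|\le1$ gives an example: let $A^J=A$ if $J\cap P=\emptyset$, and $A^J=0$ otherwise.

A pair $\{i,j\}$ is \emph{strong} if $|x_{ij}(u)|\le\eps/R_*$ for some $u\in[0,t]$, and \emph{weak} otherwise. For a weak pair, $\|\tilde\cL_{ij}(u)\|\le a_{ij}(u)$, where
\[
a_{ij}(u)=\frac CN\Bigl(1+|x_{ij}(u)|^{-3}\,\one\bigl\{\eps/R_*<|x_{ij}(u)|\le R(u)\eps\ \text{ or }\ |x_{ij}(u)|>1/R(u)\bigr\}\Bigr).
\]
A \emph{path} of length $m\ge0$ is a sequence $\gamma=(i_0,\dots,i_m)$ of distinct indices. We also write $\gamma$ for its set of vertices. If $e_1,\dots,e_q$ are its weak edges, in order, its weight is
\[
\wt_s(\gamma)=\int_{t\ge u_1\ge\dots\ge u_q\ge s}\ \prod_{r=1}^q2a_{e_r}(u_r)\,\dd u_r .
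\]
The weight is $1$ if $q=0$. A path \emph{from $P$ to $J$} starts in $P$ and ends at its first visit to $J$. Let $\Pi_s(P,J)$ be the total weight of all such paths.

\begin{Lemma}\label{Lemma:LR}
For disjoint $K,J\subset[N]$ we have $\|A_s^K-A_s^{K\cup J}\|\le2\sum\wt_s(\gamma)$, where the sum runs over the paths from $P$ to $J$ that avoid $K$. In particular,
\begin{equation}\label{anyJ}
\delta_i(s)\le4\,\Pi_s(P,J)\qquad\text{for every }J\ni i.
\end{equation}
\end{Lemma}
\begin{proof}
We use downward induction on $|K|$. There is nothing to prove if $J=\emptyset$. Otherwise let $J^+\supset J$ be the set of indices joined to $J$ by a chain of strong pairs outside $K$, and let $K^+=K\cup J^+$. We compare both $A^K_s$ and $A^{K\cup J}_s$ with $A^{K^+}_s$ by Duhamel's formula. Terms on subsets of $J^+$ annihilate $A_u^{K^+}$. The remaining terms in the difference of the generators belong to weak pairs with $i\notin K^+$ and $j\in J^+$. Such a term annihilates $A_u^{K^+\cup\{i\}}$. Since the evolutions are contractions,
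\[
\|A_s^K-A_s^{K\cup J}\|\le2|P\cap J^+|+\sum_{i\notin K^+,\,j\in J^+}\int_s^t2a_{ij}(u)\,\|A_u^{K^+}-A_u^{K^+\cup\{i\}}\|\,\dd u.
\]
For each $j\in J^+$ fix a shortest strong chain in $J^+$ from $j$ to $J$. For $j\in P$ this is a path of weight $1$, which accounts for the first term. In the second term we apply the induction hypothesis, which gives paths $\gamma'$ from $P$ to $i$ that avoid $K^+$. We extend $\gamma'$ by the edge $(i,j)$ and the chain of $j$. The resulting path has weight $\int_s^t2a_{ij}(u)\wt_u(\gamma')\,\dd u$. All paths obtained are distinct, because $j$ is their first vertex in $J^+$.

For \eqref{anyJ}, compare $A_u$ and $A_u^{\{i\}}$ with $A^J_u$, and note that $\wt_u\le\wt_s$ for $u\ge s$.
\end{proof}

The freedom to enlarge $J$ in \eqref{anyJ} lets us stop a second path when it meets a first one. For this reason we will only have to integrate over trees.

A measure $\mu$ on $\{|v|\le v_*\}$ is \emph{admissible up to time $t$} if its mass is at most $1$ and, for every $u\in(-\infty,t]$, its image under $z\mapsto x(u)$ has density at most $\rho_*:=C_f\int e^{-|v|/C_f}\dd v$. The measure $f_0\,\dd z$ is admissible. Let $\mu$ be admissible, let $z_i$ be fixed with $|v_i|\le v_*$, and let $I\subset[0,t]$ be an interval. Then
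\begin{equation}\label{encounter}
\mu\Bigl(\bigl\{z_j:\min_{u\in I}|x_{ij}(u)|\le r\bigr\}\Bigr)\lesssim r^2(|I|+r).
\end{equation}
Indeed, such a pair is within distance $(1+2v_*)r$ during the time interval of length $r$ preceding the minimum, so \eqref{encounter} follows from Fubini's theorem. Using also $R_*\le R(u)$, we get for large $N$
\begin{equation}\label{edge}
\mu\bigl(\{z_j:\{i,j\}\text{ is strong}\}\bigr)\le\frac1{4N},\qquad
\int a_{ij}(u)\,\mu(\dd z_j)\le\frac{C_0\log R(u)}N .
\end{equation}

\begin{Lemma}\label{Lemma:trees}
There are numbers $c_m=c_m(s)$ with $\sum_m2^mc_m\le\Lambda(s):=2R(s)^{1/8}$ such that the following holds. In a) and b), the variables that are not fixed are integrated against admissible measures, and the fixed ones have speed at most $v_*$.
\begin{enumerate}[a)]
\item If $\gamma$ has length $m$ and at most one of its variables is fixed, then $\int\wt_s(\gamma)\le c_mN^{-m}$.
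\item If $(z_j)_{j\in J}$ is fixed, then $\int\Pi_s([N],J)\le|J|\Lambda(s)$, and $\int\Pi_s(\{l\},J)\le|J|\Lambda(s)/N$ for $l\notin J$.
\item For every observable with roots $[N]$ we have $\IE\,\delta_i(s)^2\le16\Lambda(s)^2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
a) Choose which $q$ edges are weak and fix their times. Integrate the variables one by one, from the ends of the path towards the fixed vertex, using \eqref{edge}. With $L=2C_0\int_s^T\log R(u)\,\dd u$ this gives the claim for
\[
c_m=\sum_{q=0}^m\binom mq4^{q-m}\frac{L^q}{q!}.
\]
We have $\sum_m2^mc_m=2e^{4L}\le\Lambda(s)$ by \eqref{choiceM}.

b) There are at most $|J|N^m$, respectively $|J|N^{m-1}$, paths of length $m$. Each has exactly one vertex in $J$.

c) By \eqref{anyJ}, $\delta_i(s)^2\le16\sum_\gamma\wt_s(\gamma)\,\Pi_s([N],\gamma)$, where $\gamma$ runs over the paths that end in $i$. Integrate first over the variables outside $\gamma$ using b), and then use a). The result is at most $16\Lambda(s)\sum_m(m+1)c_m$.
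\end{proof}

\section{Laws of large numbers}
The first estimate of this section shows that the regularized dynamics creates few correlations. It allows for measures $\mu$ other than $f_0$, so that it can be applied to atoms that are about to collide.

\begin{Proposition}\label{Prop:factor}
Let $k\ge2$ and $|v_1|\le v_*$, and let $\mu$ be admissible up to time $t$. Then
\[
\int\bigl\|\tilde\varrho_t^{(k)}(z_1,\dots,z_k)-\tilde\varrho_t^{(k-1)}(z_1,\dots,z_{k-1})\otimes\tilde\varrho_t(z_k)\bigr\|\prod_{1<j<k}f_0(z_j)\,\dd z_j\ \mu(\dd z_k)\le\frac{CR_0^{1/4}}N.
\]
\end{Proposition}
\begin{proof}
The dimension is finite, so it suffices to test against $AB$, where $A$ acts on $P=\{1,\dots,k-1\}$, $B$ acts on site $k$, and both are fixed and of norm at most $1$. We regard them as observables with roots $P$ and $\{k\}$. We write $\delta_i^A$, $\delta^B_i$, $\wt$, $\Pi$, $\Lambda$ for the quantities at $s=0$.

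In this proof, $\IE$ integrates $z_k$ against $\mu$ and all other variables except $z_1$ against $f_0$. The operator $\IE_q$ integrates only $z_{k+1},\dots,z_q$, and is the identity for $q\le k$. We claim that, for any $j\ne k$ and any choice of $q=q(\gamma)$,
\begin{equation}\label{twopaths}
\sum_{\gamma\text{ starting in }P}\IE\Bigl[\wt(\gamma)\;\IE_q\,\Pi\bigl(\{k\},\gamma\cup P\cup\{j\}\bigr)\Bigr]\le\frac{C\Lambda^2}N .
\end{equation}
Let $\gamma$ have length $m$. If $k\notin\gamma$, we integrate first over the variables outside $\gamma\cup P\cup\{j\}$. By Lemma~\ref{Lemma:trees}b), the second factor gives at most $(m+k+1)\Lambda/N$. There are at most $kN^m$ such paths. If $k\in\gamma$, the second factor equals $1$, but there are at most $kmN^{m-1}$ such paths. Now \eqref{twopaths} follows from Lemma~\ref{Lemma:trees}a).

\medskip\noindent 1) \emph{The evolution is almost multiplicative.} From \eqref{generator},
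\[
\tilde\cL(A_uB_u)-(\tilde\cL A_u)B_u-A_u\tilde\cL B_u=\frac1N\sum_{i,j,a,b}\Upsilon_{ab}(x_{ij})\,[d^*_{a,i},A_u]\,[B_u,d_{b,j}].
\]
Hence $\|\tilde\cU_{0,t}(AB)-A_0B_0\|\le\frac CN\sum_{i,j}\delta_i^A\delta_j^B$. For each $j\ne k$, \eqref{anyJ} and \eqref{twopaths} give $\IE\sum_i\delta_i^A\delta_j^B\le C\Lambda^2/N$. For $j=k$ we use $\delta_k^B\le1$ and $\IE\sum_i\delta^A_i\le C\Lambda$. So
\[
\IE\|\tilde\cU_{0,t}(AB)-A_0B_0\|\le C\Lambda^2/N.
\]

\noindent 2) \emph{The covariance of $A_0$ and $B_0$ is small.} For an operator $Y$ depending on $z_1,\dots,z_N$, let $\mathcal E_iY=\tr_i(\varrho_0(z_i)_iY)\otimes1_i$, followed by the integration of $z_i$ against $f_0$ if $i>k$. These maps are commuting projections. Their product is $\omega(Y):=\IE_N\tr(\Gamma_0Y)$. Let
\[
Y_i=\mathcal E_1\cdots\mathcal E_{i-1}(1-\mathcal E_i)B_0,\qquad\text{so that}\qquad B_0-\omega(B_0)=\sum_iY_i.
\]
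The operator $A_0^{\{i\}}$ acts trivially on site $i$ and does not depend on $z_i$. Therefore $\mathcal E_i(A_0^{\{i\}}Y_i)=A_0^{\{i\}}\mathcal E_iY_i=0$, and
\[
\omega(A_0B_0)-\omega(A_0)\omega(B_0)=\sum_i\omega\bigl((A_0-A_0^{\{i\}})Y_i\bigr).
\]
In $Y_i$ we may replace $B_0$ by $B_0-B_0^{\{i\}}$, so $\|Y_i\|\le(\IE_{i-1}+\IE_i)\delta_i^B$. We bound $\delta_i^A$ by paths $\gamma$ from $P$ to $i$. For each of them we bound $\delta_i^B$ by \eqref{anyJ} with $J=\gamma\cup P$. Then \eqref{twopaths}, with $j=1$, yields
\[
\IE|\omega(A_0B_0)-\omega(A_0)\omega(B_0)|\le C\Lambda^2/N.
\]

\noindent 3) \emph{Identification of the factors.} We have $\tr(AB\,\tilde\varrho_t^{(k)})=\omega(\tilde\cU_{0,t}(AB))$. The number $\tr(A\tilde\varrho_t^{(k-1)})$ is the $f_0$-average of $\omega(A_0)$ over $z_k$. Now $\omega(A_0^{\{k\}})$ does not depend on $z_k$, and $\IE\,\delta_k^A\le C\Lambda/N$ by Lemma~\ref{Lemma:trees}a), whether $z_k$ has law $\mu$ or $f_0$. Thus $\IE|\omega(A_0)-\tr(A\tilde\varrho_t^{(k-1)})|\le C\Lambda/N$. In the same way, $\|B_0-B_0^P\|\le2\Pi(\{k\},P)$ and Lemma~\ref{Lemma:trees}b) give $\IE|\omega(B_0)-\tr(B\tilde\varrho_t(z_k))|\le C\Lambda/N$. Since $\Lambda^2=4R_0^{1/4}$, the proof is complete.
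\end{proof}

The second estimate is a law of large numbers that is uniform over all ways of attaching signs to the atoms. This uniformity will make it applicable to an unknown quantum state. For a real matrix $\mathsf M$ and a bounded real kernel $m$, let
\begin{align*}
\|\mathsf M\|_\square&=\sup_{\zeta\in[-1,1]^N}\sum_i\Bigl|\sum_j\mathsf M_{ij}\zeta_j\Bigr|,\\
\|m\|_\square&=\sup_{|\phi|,|\phi'|\le1}\iint\phi(z)\,m(z,z')\,\phi'(z')\,f_0(z)f_0(z')\,\dd z\,\dd z'.
\end{align*}

\begin{Lemma}\label{Lemma:cut}
Let $\mathsf M_{ij}=m(z_i,z_j)$ for $i\ne j$ and $\mathsf M_{ii}=0$. Then
\[
\IE\|\mathsf M\|_\square\le CN^2\|m\|_\square+CN^{3/2}\|m\|_{L^2(f_0\otimes f_0)}.
\]
\end{Lemma}
\begin{proof}
Let $\epsilon_i$ be independent random signs. For a class of functions $\phi$, we use the symmetrization and contraction inequalities \cite[Ch.~4 and 6]{LT}:
\[
\IE\sup_\phi\sum_i\bigl(\phi(z_i)-\IE\phi\bigr)\le2\,\IE\sup_\phi\sum_i\epsilon_i\phi(z_i),\qquad
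\IE\sup_\phi\sum_i\epsilon_i|\phi(z_i)|\le\IE\sup_\phi\sum_i\epsilon_i\phi(z_i).
\]
The matrix $\mathsf M$ is four times the average of its blocks $J\times J^c$ over all $J\subset[N]$. It is therefore enough to treat one block, whose row and column variables are independent. We condition on the columns and apply both inequalities. This bounds the expected norm of the block by
\[
N\,\IE\sup_\zeta\int\Bigl|\sum_{j\notin J}m(z,z_j)\zeta_j\Bigr|f_0(z)\,\dd z+2\sum_{j\notin J}\IE\Bigl|\sum_{i\in J}\epsilon_im(z_i,z_j)\Bigr|.
\]
The second term is at most $2N^{3/2}\|m\|_{L^2}$. The supremum in the first term equals
\[
\sup_{|\phi|\le1}\sum_{j\notin J}\Bigl|\int\phi(z)m(z,z_j)f_0(z)\,\dd z\Bigr|.
\]
By the same two inequalities, its expectation is at most
\[
N\|m\|_\square+2\,\IE\int\Bigl|\sum_{j\notin J}\epsilon_jm(z,z_j)\Bigr|f_0(z)\,\dd z\le N\|m\|_\square+2N^{1/2}\|m\|_{L^2}.\qedhere
\]
\end{proof}

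\section{Removing the intermediate scales}
\begin{Proposition}\label{Prop:remove}
For every observable $A$ with roots $[N]$ and every $t\le T$,
\[
\IE\,\|\cU_{0,t}A-\tilde\cU_{0,t}A\|\lesssim NR_*^{-1/8}.
\]
\end{Proposition}
\begin{proof}
Let $I=[s,s']\subset[0,t]$ be an interval such that $R$ is constant on $[s,s')$ and $|I|\le\tau:=R^{-1/2}$. We will show that
\begin{equation}\label{window}
\IE\,\|\cU_{s,s'}A_{s'}-A_s\|\lesssim N\Lambda(s)\,\tau^{3/2}.
\end{equation}
This suffices. Indeed, $\cU_{0,t}A-A_0=\sum_I\cU_{0,s}(\cU_{s,s'}A_{s'}-A_s)$ for any partition of $[0,t]$. Each of the $M$ values of $R$ needs at most $1+T/\tau$ intervals, and $\Lambda(s)\tau^{1/2}=2R^{-1/8}$. Below, $|\cdot|_2$ is the Euclidean norm on $\IR^N$.

\medskip\noindent 1) \emph{Size of the interaction during $I$.} For $i\ne j$ and $\lambda\ge1$ let
\[
g^\lambda_{ij}=\frac1N\int_I|x_{ij}(u)|^{-3}\,\one_{|x_{ij}(u)|>\lambda\eps}\,\dd u,
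\]
and let $g^\lambda_{ii}=0$. Integration along the whole line gives $g_{ij}^\lambda\le3\lambda^{-2}|v_i-v_j|^{-1}$. Together with \eqref{decay}, this yields
\begin{equation}\label{moments}
\IE[g_{ij}^\lambda\,|\,z_i]\le\frac{C\tau\log N}N,\qquad
\IE[(g_{ij}^\lambda)^2\,|\,z_i]\le\frac3{\lambda^2}\,\IE\Bigl[\frac{g_{ij}^\lambda}{|v_i-v_j|}\,\Big|\,z_i\Bigr]\le\frac{C\tau\log N}{N\lambda^2}.
\end{equation}
Let $g_{ij}=g^R_{ij}$ and $\theta_{ij}=g^1_{ij}+\tau/N$, with row sums $g_i$ and $\theta_i$. Given $z_i$, the entries of row $i$ are independent. Hence
\[
\IE\,\theta_i^2\lesssim\tau,\qquad\operatorname{Var}(g_i\,|\,z_i)\lesssim\tau R^{-2}=\tau^5.
\]
Let $\bar g=2C\tau\log N$ with the constant of \eqref{moments}. Then $\bar g\le1$ for large $N$, and $\IE[g_i\,|\,z_i]\le\bar g/2$. It follows that $\IE[g_i^2\one_{g_i>\bar g}]\lesssim\tau^5$ and $\IP(g_i>\bar g)\lesssim\tau^3$.

We call $i$ \emph{bad} if $g_i>\bar g$, or if atom $i$ comes within distance $\eps$ of another atom during $I$. Otherwise $i$ is \emph{good}. By \eqref{encounter}, $\IP(i\text{ bad})\lesssim\tau$. Let
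\[
y_i=\sum_jg_{ij}\one_{\{i\text{ or }j\text{ bad}\}},\qquad
y_i'=\frac1N\sum_{j\ne i}\int_I|x_{ij}(u)|^{-1}\one_{|x_{ij}(u)|\le1/R}\,\dd u.
\]
We have $y_i^2\le\bar gy_i+g_i^2\one_{g_i>\bar g}$ and $\sum_iy_i\le2\sum_{i\text{ bad}}g_i$. Therefore
\[
|y|_2^2\le\sum_i\bigl(2\bar g^2\one_{\{i\text{ bad}\}}+3g_i^2\one_{g_i>\bar g}\bigr).
\]
Jensen's inequality gives $\IE(y_i')^2\le C\tau^2/R$. Altogether,
\begin{equation}\label{small}
\IE\bigl(|y|_2^2+|y'|_2^2+\bar g^2|\theta|_2^2\bigr)\lesssim N\tau^3.
\end{equation}

\noindent 2) \emph{A unitary change of variables.} Let
\[
\mathcal V(u)=\frac\ii N\sum_{i<j\text{ good}}\bigl[W_{R\eps,1/R}(x_{ij}(u))_{ij},\,\cdot\,\bigr],\qquad
\cG(u)=\int_s^u\mathcal V(u')\,\dd u',\qquad
\mathcal R=\cL-\tilde\cL-\mathcal V.
\]
The maps $e^{-r\cG}$ are unitary conjugations, hence isometries. The pair terms of $\cG$ satisfy $\|\cG_{ij}\|\le Cg^\circ_{ij}$, where $g^\circ$ is the restriction of $(g_{ij})$ to good indices. The matrix $g^\circ$ is symmetric with row sums at most $\bar g$, so its norm on $\ell^2$ is at most $\bar g$. Let
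\[
A_{u,r}=e^{-r\cG(u)}A_u,\qquad \bar\ell_i(r)=\sup_{u\in I,\ 0\le r'\le r}\ell_i(A_{u,r'}),\qquad\bar\ell=\bar\ell(1).
\]
The part of $\cG$ that does not involve site $i$ generates an evolution that preserves $\ell_i$. Duhamel's formula and \eqref{term} therefore give
\[
\bar\ell_i(r)\le\delta_i(s)+C\int_0^r\sum_jg^\circ_{ij}\bigl(\bar\ell_i(r')+\bar\ell_j(r')\bigr)\,\dd r'.
\]
By Gronwall's lemma, $|\bar\ell|_2\le C|\delta(s)|_2$. Lemma~\ref{Lemma:trees}c) then yields
\begin{equation}\label{lbar}
\IE\,|\bar\ell|_2^2\le CN\Lambda(s)^2.
\end{equation}

We have $\partial_uA_u=-\tilde\cL A_u$ and $\partial_ue^{-\cG}=-\int_0^1e^{-r\cG}\mathcal Ve^{-(1-r)\cG}\dd r$. For any map $\mathcal X$,
\[
\mathcal Xe^{-\cG}-e^{-r\cG}\mathcal Xe^{-(1-r)\cG}=\int_0^re^{-r'\cG}[\cG,\mathcal X]\,e^{-(1-r')\cG}\,\dd r'.
\]
Combining these identities, we find
\[
(\partial_u+\cL)A_{u,1}=\mathcal RA_{u,1}+\int_0^1e^{-r\cG}\bigl[\cG,\tilde\cL+(1-r)\mathcal V\bigr]A_{u,1-r}\,\dd r.
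\]
Now $\partial_u(\cU_{s,u}A_{u,1})=\cU_{s,u}(\partial_u+\cL)A_{u,1}$ and $A_{s,1}=A_s$. Hence
\begin{equation}\label{three}
\begin{split}
\|\cU_{s,s'}A_{s'}-A_s\|\le{}&\int_I\|\mathcal RA_{u,1}\|\,\dd u+\sup_{0\le r\le1}\int_I\bigl\|[\cG,\tilde\cL+(1-r)\mathcal V]A_{u,1-r}\bigr\|\,\dd u\\
&+\sup_{0\le r\le1}\|\cG(s')A_{s',r}\|.
\end{split}
\end{equation}

\noindent 3) \emph{The first two terms in \eqref{three}.} The generator $\mathcal R$ contains $W_{R\eps,1/R}$ for the pairs with a bad index, and $U\one_{|x|\le1/R}$ for all pairs. By \eqref{term}, the first term is at most $C|\bar\ell|_2(|y|_2+|y'|_2)$.

In the second term, $\cG_{ij}$ commutes with all terms that involve neither $i$ nor $j$. If $i$ is good, it keeps a distance $\eps$ from all other atoms. So $\int_I(\|\tilde\cL_{il}\|+\|\mathcal V_{il}\|)\,\dd u\le C\theta_{il}$ for every $l\neq i$, and $\int_I\|\tilde\cL_i\|\,\dd u\le C\tau\le C\theta_i$. By \eqref{term}, the second term is at most
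\[
C\sum_{i,j,l}g^\circ_{ij}\,\theta_{il}\,(\bar\ell_i+\bar\ell_j+\bar\ell_l)\le C\bar g\,|\theta|_2\,|\bar\ell|_2.
\]
By \eqref{small}, \eqref{lbar} and the Cauchy-Schwarz inequality, both terms obey the bound \eqref{window}.

\medskip\noindent 4) \emph{The third term.} Here we use the cancellation in $W$. Expand $W_{R\eps,1/R}$ in a product basis of Hermitian matrices. Then $\cG(s')$ is a finite sum of maps of the form
\[
\frac\ii2\sum_{i\ne j\text{ good}}\mathsf M_{ij}\,[\mathsf a_i\mathsf b_j,\,\cdot\,],\qquad
\mathsf M_{ij}=m(z_i,z_j),\quad m(z,z')=\frac1N\int_I\psi\bigl(x(u)-x'(u)\bigr)\,\dd u.
\]
Here $\mathsf a,\mathsf b$ are Hermitian with norm at most $1$, $\psi$ is a real component of $W_{R\eps,1/R}$, and $\mathsf M_{ii}:=0$. With $Y=A_{s',r}$ we have $[\mathsf a_i\mathsf b_j,Y]=[\mathsf a_i,Y]\,\mathsf b_j+\mathsf a_i[\mathsf b_j,Y]$. We treat the first summand. The second is handled in the same way after taking adjoints.

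For good $i$ let $B_i=\sum_{j\text{ good}}\mathsf M_{ij}\mathsf b_j$. The $\mathsf b_j$ commute, so they can be diagonalized simultaneously, with eigenvalues $\zeta_j\in[-1,1]$. Since $|\sum_j\mathsf M_{ij}\zeta_j|\le C\bar g$ for good $i$, we obtain $\|\sum_iB_i^2\|\le C\bar g\|\mathsf M\|_\square$. Consequently,
\begin{equation}\label{cutbound}
\Bigl\|\sum_{i\text{ good}}[\mathsf a_i,Y]B_i\Bigr\|\le2|\bar\ell|_2\,\Bigl\|\sum_{i\text{ good}}B_i^2\Bigr\|^{1/2}\le C|\bar\ell|_2\,\bigl(\bar g\,\|\mathsf M\|_\square\bigr)^{1/2}.
\end{equation}

For $|\phi|\le1$, let $\rho_\phi(u)$ be the spatial density at time $u$ of the freely transported function $\phi f_0$. Lemma~\ref{Lemma:pv}a) gives $|\widehat\psi(\xi)|\le C|\xi|/R$. By Lemma~\ref{Lemma:averaging} with $\chi=|\xi|^{1/2}$,
\[
\|m\|_\square\le\frac C{NR}\sup_{\phi,\phi'}\int_I\!\int|\xi|\,|\widehat\rho_\phi(u,\xi)|\,|\widehat\rho_{\phi'}(u,\xi)|\,\dd\xi\,\dd u\le\frac C{NR}=\frac{C\tau^2}N.
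\]
Moreover $\|m\|_{L^2}^2\lesssim\tau^5/N$ by \eqref{moments}. Lemma~\ref{Lemma:cut} gives $\IE\|\mathsf M\|_\square\lesssim N\tau^2$. With \eqref{lbar} and $\bar g\lesssim\tau$, the expectation of \eqref{cutbound} obeys the bound \eqref{window} as well.
\end{proof}

\section{Controlling the regularized dynamics}\label{sec:control}
It remains to identify $\tilde\varrho_t$. For a Borel function $\varrho(z)$ with values in the density matrices, and with $R=R(u)$, let $\mathcal F_u=\mathcal M_u+\mathcal C_u$, where
\begin{align*}
\mathcal M_u[\varrho](z)&=-\ii\Bigl[h_0(u,x(u))+\int\tr_2\bigl(V^R(x(u)-x'(u))\,(1\otimes\varrho(z'))\bigr)f_0(z')\,\dd z',\ \varrho(z)\Bigr],\\
\mathcal C_u[\varrho](z)&=\int\dd v'\,|v-v'|\int_{|b|\le R}\dd b\ f_0(z')\,\tr_2\bigl(S\,\varrho(z)\otimes\varrho(z')\,S^*-\varrho(z)\otimes\varrho(z')\bigr).
\end{align*}
In the second line $b\perp v-v'$ and $S=S^R(b,v-v')$. The point $z'=(x',v')$ is determined by
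\begin{equation}\label{parameters}
x(u)-x'(u)=\eps b.
\end{equation}

\begin{Proposition}\label{Prop:closed}
Uniformly in $t\le T$ and in $z$ with $|v|\le v_*$,
\[
\Bigl\|\tilde\varrho_t(z)-\varrho_0(z)-\int_0^t\mathcal F_u[\tilde\varrho_u](z)\,\dd u\Bigr\|\lesssim R_0^6N^{-1/6}.
\]
\end{Proposition}
\begin{proof}
We now use the much shorter time step $\tau=N^{-1/6}$, for which $R_0^3\tau\le1$ and $R_0\eps\le\tau^2$. Let $I=[s,s']$ have length at most $\tau$, with $R$ constant on $[s,s')$. We condition on $z_1=z$ and take an operator $A$ on site $1$ with $\|A\|\le1$. Errors $\lesssim R_0^6\tau^2$ are called negligible.

\medskip\noindent 1) \emph{Reduction to two atoms.} Let $\cL^{\rm far}$ be $\tilde\cL$ without the first summand of \eqref{regularized}. Then $\|\cL^{\rm far}Y\|\le CR^3\|Y\|$ for every $Y$ that acts on at most two sites. Write $i\sim j$ if $i\ne j$ and $\min_I|x_{ij}|\le R\eps$. Let $S_j$ be the propagator over $I$ of the two-body Hamiltonian $N^{-1}W(x_{1j})\one_{|x_{1j}|\le R\eps}$, so that $S_j=1$ unless $j\sim1$. Consider
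\[
\mathrm{Err}=\tr\bigl((\tilde\Gamma_{s'}-\tilde\Gamma_s)A\bigr)-\int_I\tr\bigl(\tilde\Gamma_u\cL^{\rm far}A\bigr)\,\dd u-\sum_{j\ne1}\tr\bigl(\tilde\Gamma_s(S_j^*AS_j-A)\bigr).
\]
If $1$ is isolated in the graph $\sim$, then $\mathrm{Err}=0$. If its connected component is $\{1,j\}$, we compare with the two-body evolution by Duhamel's formula and get $|\mathrm{Err}|\le CR^3\tau$. In all other cases,
\[
|\mathrm{Err}|\le C\,\#\{j:j\sim1\}\le C\,\#\bigl\{(j,l):j\sim1,\ l\notin\{1,j\},\ l\sim1\text{ or }l\sim j\bigr\}.
\]
By \eqref{encounter}, each edge has conditional probability $\lesssim R^2\tau/N$. So $\IE[|\mathrm{Err}|\,|\,z_1]\lesssim R^5\tau^2$, which is negligible.

\medskip\noindent 2) \emph{The mean field.} From \eqref{generator} and $\Upsilon_{ba}(-x)=\overline{\Upsilon_{ab}(x)}$,
\[
\cL^{\rm far}A=\ii[h_0(u,x(u))_1,A]+\frac\ii N\sum_{j\ne1}[V^R(x_{1j}(u))_{1j},A]+O(N^{-1}).
\]
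We have $\|V^R\|\le CR^3$. Proposition~\ref{Prop:factor} with $\mu=f_0\,\dd z$ shows that the time integral in $\mathrm{Err}$ has conditional expectation $\int_I\tr(A\,\mathcal M_u[\tilde\varrho_u](z))\,\dd u$, up to a negligible error.

\medskip\noindent 3) \emph{The collisions.} The sum in $\mathrm{Err}$ has conditional expectation
\begin{equation}\label{collisions}
(N-1)\int\tr\bigl(\tilde\varrho^{(2)}_s(z,z')\,(S_2^*AS_2-A)\bigr)f_0(z')\,\dd z',
\end{equation}
where $z'=z_2$. We parametrize $z'$ by $v'$, the time $u$ of closest approach and the impact parameter $b$, as in \eqref{parameters}. Then $N\,\dd z'=|v-v'|\,\dd u\,\dd b\,\dd v'$. The set where $|b|\le R$ and $u$ is within $\tau^2+R\eps/|v-v'|$ of an endpoint of $I$ has $Nf_0$-measure $\lesssim R^2\tau^2$. Its contribution is negligible. Let $\Xi$ be the remaining set of $z'$ with $|b|\le R$ and $u\in I$. Outside these two sets $S_2=1$. On $\Xi$ the whole encounter takes place within $I$, and rescaling gives $S_2=S^R(b,v-v')$.

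We want to apply Proposition~\ref{Prop:factor} at time $s$ to the measure $N\one_\Xi f_0\,\dd z'$, which has mass $\lesssim R^2$. Note that
\[
\one_\Xi\le\frac1{R\eps}\int_{s+\tau^2}^\infty\one\bigl\{|x(q)-x'(q)|\le(1+2v_*)R\eps\bigr\}\,\dd q.
\]
Fix $r\le s$ and the position $x'(r)$, and integrate over $v'$. Since $x'(q)=x'(r)+(q-r)v'$, the density of $x'(r)$ under our measure is
\[
\lesssim\frac N{R\eps}\int_{s+\tau^2}^\infty\frac{(R\eps)^3}{(q-r)^3}\,\dd q\le R^2\tau^{-4}.
\]
So the measure becomes admissible up to time $s$ after division by a number $\lesssim R^2\tau^{-4}$. Replacing $\tilde\varrho_s^{(2)}$ by $\tilde\varrho_s\otimes\tilde\varrho_s$ on $\Xi$ therefore costs $\lesssim R^2\tau^{-4}R_0^{1/4}/N$. This is negligible, because $N^{-1}=\tau^6$. Thus \eqref{collisions} equals $\int_I\tr(A\,\mathcal C_u[\tilde\varrho_s](z))\,\dd u$, up to a negligible error.

\medskip\noindent 4) \emph{Summation.} We have shown that, up to a negligible error,
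\[
\tilde\varrho_{s'}(z)-\tilde\varrho_s(z)=\int_I\bigl(\mathcal M_u[\tilde\varrho_u]+\mathcal C_u[\tilde\varrho_s]\bigr)(z)\,\dd u.
\]
The integrand is $\lesssim R^3$. Applying this to subintervals gives $\sup_z\|\tilde\varrho_u(z)-\tilde\varrho_s(z)\|\lesssim R_0^3\tau$ for $u\in I$. In the supremum norm, $\mathcal C_u$ has Lipschitz constant $\lesssim R^2$. So we may replace $\tilde\varrho_s$ by $\tilde\varrho_u$ in the integrand. Summing over at most $M+T/\tau$ intervals proves the claim.
\end{proof}

\begin{Proposition}\label{Prop:one}
For $t\le T$ we have $\|f_0\tilde\varrho_t-F^\sharp_t\|_{L^1}\lesssim R_*^{-1/8}$.
\end{Proposition}
\begin{proof}
Write $\|\varrho\|_*=\|f_0\varrho\|_{L^1}$ and $F^\sharp_t=f_0\varrho_t$. For $|w|\le2v_*$ and large $N$,
\[
|w|\int_{|b|\le R}\|S^R(b,w)-1\|\,\dd b\le\frac{2\pi|w|}{R^2}+\int\|W_{1/R,R}(x)\|\,\dd x\le C\log R.
\]
Also $\int\|V^R(y-x'(u))\|f_0(z')\,\dd z'\le C\log R$ for all $y$. Both constants are independent of $T$ and $M$. Since $f_0\le C_fe^{-|v|/C_f}$, Fubini's theorem gives
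\begin{equation}\label{lipschitz}
\|\mathcal F_u[\varrho]-\mathcal F_u[\varrho']\|_*\le C_0\log R(u)\,\|\varrho-\varrho'\|_*
\end{equation}
for functions with values in the density matrices.

Next we bound the residual $r_u=\partial_u\varrho_u-\mathcal F_u[\varrho_u]$ on an interval where $R$ is constant. If we omit the shift $\eps b$ in \eqref{parameters}, then $f_0r_u$ becomes $((\cN^\infty-\cN^R)(F_u,F_u))^\sharp$, which is controlled by \eqref{consistency}. The shift replaces $F_u(x,v')$ by $F_u(x-\eps b,v')$ in $Q^R$. For fixed $v$, the entries of the resulting difference are finite sums of products of two factors. One is an entry of $F_u(x,v)$. The other is a velocity average of an entry of $F_u$, as in Lemma~\ref{Lemma:averaging}, with a multiplier
\[
|\chi(\xi,v')|\le Cv_*\int_{|b|\le R}|e^{-\ii\eps\xi\cdot b}-1|\,\dd b\lesssim R^2(R\eps|\xi|)^{1/2}.
\]
By that lemma and the Cauchy-Schwarz inequality in $(u,x)$, the difference has norm $\lesssim R^2(R\eps)^{1/2}\le R^{-1}$ in $L^1_{u,x,v}$. Hence $\int\|r_u\|_*\,\dd u\lesssim R^{-1/2}$ on each of the $M$ intervals.

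Proposition~\ref{Prop:closed}, the bounds \eqref{lipschitz} and \eqref{choiceM}, and Gronwall's lemma now give
\[
\|\tilde\varrho_t-\varrho_t\|_*\lesssim R_0^{1/8}R_0^6N^{-1/6}+\int_0^tR(u)^{1/8}\|r_u\|_*\,\dd u\lesssim R_0^{-1}+R_*^{-3/8}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{Thm:main}}]
Let $B(z_1,\dots,z_k)$ be a Borel function with values in the operators on $(\IC^n)^{\otimes k}$, with $\|B\|\le1$. Then
\[
A^J=\frac1{kN^{k-1}}\sum_{\substack{l_1,\dots,l_k\notin J\\\text{distinct}}}B(z_{l_1},\dots,z_{l_k})_{l_1\dots l_k}
\]
is an observable with roots $[N]$. Both dynamics are symmetric under permutations of the atoms, so
\[
\IE\tr\bigl((\Gamma_t-\tilde\Gamma_t)A\bigr)=\frac{N!}{(N-k)!\,kN^{k-1}}\int\tr\Bigl(B\,\bigl((F^{N,k}_t)^\sharp-f_0^{\otimes k}\tilde\varrho^{(k)}_t\bigr)\Bigr).
\]
Here $\sharp$ is applied in each variable. We use Proposition~\ref{Prop:remove} and take the supremum over $B$. This gives
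\[
\bigl\|(F^{N,k}_t)^\sharp-f_0^{\otimes k}\tilde\varrho^{(k)}_t\bigr\|_{L^1}\lesssim R_*^{-1/8}.
\]
Repeated use of Proposition~\ref{Prop:factor} with $\mu=f_0\,\dd z$ gives
\[
\bigl\|f_0^{\otimes k}\tilde\varrho_t^{(k)}-(f_0\tilde\varrho_t)^{\otimes k}\bigr\|_{L^1}\le CR_0^{1/4}/N.
\]
Proposition~\ref{Prop:one} gives $\|(f_0\tilde\varrho_t)^{\otimes k}-(F^\sharp_t)^{\otimes k}\|_{L^1}\lesssim R_*^{-1/8}$. Since $R_*^{-1/8}=N^{-2^{-M}/400}$, the estimate \eqref{main} holds with any exponent $\kappa\le2^{-M}/500$. As $M=\lceil128\,C_0T\rceil$, we may take $\kappa=ce^{-T/c}$ with a small $c>0$ that does not depend on $T$ or $k$.
\end{proof}

\section{Other regimes, open questions}
The relative motion of the atoms is essential to the argument. It enters through the averaging lemma and through the short duration of each encounter. Atoms at rest, for which the failure of standard optics is reported in \cite{JRLY1,JRLY2}, are excluded by \eqref{decay}. It would be interesting to describe the crossover when the thermal speed tends to zero with $N$. Encounters cease to be binary at speeds of order $N^{-1/3}$, where the collisional scale reaches the distance between neighbours.

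We have taken the master equation \eqref{generator} and the straight paths as given. If the dipole force is allowed to deflect the atoms, the geometry of the encounters depends on the internal states, and Lemma~\ref{Lemma:trees} is no longer available.

Finally, we made no attempt to optimize the exponent $\kappa$. Its decay in $T$ comes from the moving cut-off, and we do not know whether \eqref{main} holds with an exponent that is independent of $T$.

\begin{thebibliography}{99}\small
\bibitem{Alaeian} H. Alaeian, A. Skljarow, S. Scheel, T. Pfau, R. L\"ow. Manipulating the dipolar interactions and cooperative effects in confined geometries. arXiv:2401.08831.
\bibitem{AM} R. Alicki, J. Messer. Nonlinear quantum dynamical semigroups for many-body open systems. \emph{J. Stat. Phys.} 32 (1983), 299--312.
\bibitem{AFKK} N. Alon, W. Fernandez de la Vega, R. Kannan, M. Karpinski. Random sampling and approximation of MAX-CSPs. \emph{J. Comput. System Sci.} 67 (2003), 212--243.
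\bibitem{AC} N. H. Amini, S. Chalal. Quantitative propagation of chaos for Lindblad dynamics. arXiv:2605.06973.
\bibitem{Anderson} P. W. Anderson. Pressure broadening in the microwave and infra-red regions. \emph{Phys. Rev.} 76 (1949), 647--661.
\bibitem{Ayi} N. Ayi. From Newton's law to the linear Boltzmann equation without cut-off. \emph{Comm. Math. Phys.} 350 (2017), 1219--1274.
\bibitem{Baranger} M. Baranger. General impact theory of pressure broadening. \emph{Phys. Rev.} 112 (1958), 855--865.
\bibitem{CCL} E. A. Carlen, M. C. Carvalho, M. P. Loss. Chaos, ergodicity and equilibria in a quantum Kac model. \emph{Adv. Math.} 358 (2019), 106827.
\bibitem{CL} C.-F. Chen, A. Lucas. Operator growth bounds from graph theory. \emph{Comm. Math. Phys.} 385 (2021), 1273--1323.
\bibitem{DMTL} G. De Palma, M. Marvian, D. Trevisan, S. Lloyd. The quantum Wasserstein distance of order 1. \emph{IEEE Trans. Inform. Theory} 67 (2021), 6627--6643.
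\bibitem{DHM} Y. Deng, Z. Hani, X. Ma. Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818.
\bibitem{DJW} Y. Deng, N. Jiang, Y. Wu. Long time derivation of the Boltzmann equation from dynamics of short-range potentials. arXiv:2611.20208.
\bibitem{Duemcke} R. D\"umcke. The low density limit for an $N$-level system interacting with a free Bose or Fermi gas. \emph{Comm. Math. Phys.} 97 (1985), 331--359.
\bibitem{FHM} R. Friedberg, S. R. Hartmann, J. T. Manassah. Frequency shifts in emission and absorption by resonant systems of two-level atoms. \emph{Phys. Rep.} 7 (1973), 101--179.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76 (1988), 110--125.
\bibitem{HL} K. Hepp, E. H. Lieb. Phase transitions in reservoir-driven open systems with applications to lasers and superconductors. \emph{Helv. Phys. Acta} 46 (1973), 573--603.
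\bibitem{HMS} R. M. H\"ofer, A. Mecherbet, R. Schubert. Non-existence of mean-field models for particle orientations in suspensions. \emph{J. Nonlinear Sci.} 34 (2024).
\bibitem{JRLY1} J. Javanainen, J. Ruostekoski, Y. Li, S.-M. Yoo. Shifts of a resonance line in a dense atomic sample. \emph{Phys. Rev. Lett.} 112 (2014), 113603.
\bibitem{JRLY2} J. Javanainen, J. Ruostekoski, Y. Li, S.-M. Yoo. Exact electrodynamics versus standard optics for a slab of cold dense gas. \emph{Phys. Rev. A} 96 (2017), 033835.
\bibitem{Keaveney} J. Keaveney, A. Sargsyan, U. Krohn, I. G. Hughes, D. Sarkisyan, C. S. Adams. Cooperative Lamb shift in an atomic vapor layer of nanometer thickness. \emph{Phys. Rev. Lett.} 108 (2012), 173601.
\bibitem{Lanford} O. E. Lanford. Time evolution of large classical systems. In \emph{Dynamical Systems, Theory and Applications}, Lecture Notes in Phys. 38, Springer, 1975, 1--111.
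\bibitem{LP} D. Lazarovici, P. Pickl. A mean field limit for the Vlasov-Poisson system. \emph{Arch. Ration. Mech. Anal.} 225 (2017), 1201--1231.
\bibitem{LT} M. Ledoux, M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{LM} J. A. Leegwater, S. Mukamel. Self-broadening and exciton line shifts in gases: Beyond the local-field approximation. \emph{Phys. Rev. A} 49 (1994), 146--155.
\bibitem{Lehmberg} R. H. Lehmberg. Radiation from an $N$-atom system. I. General formalism. \emph{Phys. Rev. A} 2 (1970), 883--888.
\bibitem{Lindblad} G. Lindblad. On the generators of quantum dynamical semigroups. \emph{Comm. Math. Phys.} 48 (1976), 119--130.
\bibitem{Lorentz} H. A. Lorentz. \emph{The Theory of Electrons}. Teubner, 1909.
\bibitem{OpenAI} OpenAI. The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals. Preprint, 2026, github.com/openai/math.
\bibitem{RWW} C. Rubiliani, M. Wesle, T. Wessel. Lieb-Robinson bounds for irreversible dynamics via adaptive Dyson expansion. arXiv:2610.12731.
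\bibitem{RV} M. Rudelson, R. Vershynin. Sampling from large matrices: an approach through geometric functional analysis. \emph{J. ACM} 54 (2007), Art. 21.
\bibitem{SPC} T. Schoger, R. Pierrat, N. Cherroret. Microscopic theory of the collective optical response of dilute atomic clouds at finite temperature. arXiv:2609.29786.
\bibitem{SVC} E. W. Smith, C. R. Vidal, J. Cooper. Classical path methods in line broadening. I. The classical path approximation. \emph{J. Res. Nat. Bur. Standards} 73A (1969), no.~4.
\bibitem{Yudovich} V. I. Yudovich. Non-stationary flow of an ideal incompressible liquid. \emph{USSR Comput. Math. Math. Phys.} 3 (1963), 1407--1456.
\end{thebibliography}
\end{document}
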